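\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
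\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{Im}

\title{Slices and intersections of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the dimension of \emph{every} slice, by a sphere or by a chain, of the limit set of a convex cocompact group of real or complex hyperbolic isometries. No slice is larger than Marstrand's theorem predicts, unless a non-elementary subgroup preserves a proper totally geodesic subspace. In all cases we compute the supremum of the dimensions of the slices.

We prove a similar theorem for the intersection of two limit sets in arbitrary position. These are the analogues, for Kleinian groups, of Furstenberg's slicing and intersection conjectures.

Both rest on a rigidity theorem for measures invariant under a single diagonalizable element: positive entropy along a subgroup forces maximal entropy transverse to it.
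\end{abstract}

\section{Introduction}
Let $\Gamma$ be a non-elementary convex cocompact group of isometries of a real or complex hyperbolic space $\Hyp$. We endow $\partial\Hyp$ with a Gromov metric, so that the dimension of the limit set $\Lambda_\Gamma$ is the growth exponent $\delta(\Gamma)$. We study the slices $\Lambda_\Gamma\cap\partial Y$, where $Y$ is a totally geodesic subspace. In the real case $\partial Y$ is a round sphere. In the complex case the main example is a chain, the boundary of a complex geodesic. Marstrand's theorem suggests that a slice should have dimension at most $(\delta(\Gamma)-\codim\partial Y)_+$, where $t_+=\max\{t,0\}$.

Dufloux \cite{Du} showed that slices by chains control the dimension of $\Lambda_\Gamma$ in the spherical metric. He constructed Schottky groups whose limit set meets each chain in at most two points. For general $\Gamma$ he asked whether a \emph{typical} chain has the expected behaviour, which he called transverse measure saturation.

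Here we deal with \emph{all} slices. There is an obvious obstruction: the slice contains the limit set of the stabilizer $\Gamma_Y$ of $Y$ in $\Gamma$, and this may be large. Our first theorem says that stabilizers account for the largest slices.

\begin{theoremA}[section \ref{ss.slices}]
\begin{enumerate}
\item If no non-elementary subgroup of $\Gamma$ preserves a proper totally geodesic subspace, then for every totally geodesic subspace $Y$,
\[ \dimB(\Lambda_\Gamma\cap\partial Y)\le(\delta(\Gamma)-\codim\partial Y)_+ . \]
\item Let $\Hyp$ be real and $\Gamma$ arbitrary. As $S$ ranges over the round $k$-spheres and $Y$ over the totally geodesic subspaces, $\Hyp$ included,
\[ \sup_S\dim(\Lambda_\Gamma\cap S)=\sup_Y\big(\delta(\Gamma_Y)-(\dim\partial Y-k)_+\big)_+ . \]
The same number bounds $\dimB(\Lambda_\Gamma\cap\Sigma)$ for every compact $C^1$ submanifold $\Sigma$ of dimension $k$.
\item Let $\Hyp$ be complex and $\Gamma$ arbitrary. As $C$ ranges over the chains and $Y$ over the complex totally geodesic subspaces,
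\[ \sup_C\dim(\Lambda_\Gamma\cap C)=\sup_Y\big(\delta(\Gamma_Y)-2(\dim_\C Y-1)\big)_+ . \]
\end{enumerate}
In 2 and 3 the dimension of a slice may be its Hausdorff dimension or its upper box dimension $\dimB$.
\end{theoremA}

For example, let $\Gamma\subset\mathbf{PSL}_2(\C)$ have no non-elementary subgroup preserving a circle. Then every $C^1$ curve meets $\Lambda_\Gamma$ in dimension at most $(\delta(\Gamma)-1)_+$. The hypothesis of part 1 holds for almost every Schottky group, by \cite{BGGT}.

A sphere is itself a limit set, and one may ask the same question about two groups.

\begin{theoremB}[theorem \ref{th.intersection}]
Let $\Gamma_1,\Gamma_2$ be convex cocompact groups of M\"obius transformations of $\mathbf S^d$. Assume that neither has a non-elementary subgroup preserving a proper subsphere, and that no non-elementary subgroup of $\Gamma_1$ is conjugate to a subgroup of $\Gamma_2$. Then for every M\"obius transformation $\phi$,
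\[ \dimB\big(\Lambda_{\Gamma_1}\cap\phi(\Lambda_{\Gamma_2})\big)\le(\delta(\Gamma_1)+\delta(\Gamma_2)-d)_+ . \]
If $d=1$ the first assumption is empty, and $\phi$ may be any $C^1$ diffeomorphism.
\end{theoremB}

Statements of this kind go back to Furstenberg \cite{Fu}. His conjecture on the intersection of sets invariant under multiplication by $2$ and by $3$ was proved by Shmerkin \cite{Sh} and by Wu \cite{Wu1}, who also treated slices of certain self-similar sets. In those problems the direction of a slice evolves under magnification by an irrational rotation. For a limit set it evolves by the frame flow, which has a vast supply of invariant measures, and exceptional slices do occur. The earlier results on limit sets that we know of concern typical slices \cite{Du,Du2}, two subgroups of one discrete group \cite{SS}, or the topology of geodesic planes in acylindrical manifolds \cite{MMO}.

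We therefore need a theorem about all invariant measures. Let $G$ be $\mathbf{PO}(1,n)$ or $\mathbf{PU}(1,n)$, let $a$ be the unit translation along a geodesic, and let $N$ be the unstable horospherical group of $a$. If $Y$ contains the axis of $a$, write $G_Y$ for its stabilizer in $G$ and $N_Y=N\cap G_Y$. For an $a$-invariant measure $m$, let $h_m$ be the entropy and $h_m(U)$ the entropy along a subgroup $U$ of $N$. The latter is the dimension of $m$ along $U$ in the sense of \cite{Du}.

\begin{theoremC}[section \ref{ss.measures}]
Let $\Gamma$ be a discrete subgroup of $G$, and $m$ a compactly supported $a$-ergodic probability measure on $G/\Gamma$ with $h_m>0$. There is a totally geodesic subspace $Y$ containing the axis of $a$ such that $m$ is carried by one orbit of $G_Y$ and, for every connected subgroup $U\subset N$ normalized by $a$,
\[ h_m(U)\le\big(h_m-\dim N_Y+\dim(U\cap N_Y)\big)_+ . \]
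Dimensions are taken in the Gromov metric. Equality holds if $U$ is normal in $N$.
\end{theoremC}

Thus saturation is not a special feature of the Bowen--Margulis--Sullivan measure. Nor is it confined to rank one. In the next statement $\tr$ is the sum of the weights of $a$, and $H^+$ is the unstable subgroup of $H$.

\begin{theoremD}[section \ref{ss.proofs}]
Let $G$ be a linear Lie group, $\Gamma$ a discrete subgroup, and $H$ a closed subgroup with Lie algebra $\h\simeq\mathfrak{sl}_2(\R)$, such that $\g/\h$ is a non-trivial irreducible $\h$-module. Let $a\in H$ be the exponential of a non-zero diagonalizable element of $\h$. Let $m$ be a compactly supported $a$-ergodic probability measure on $G/\Gamma$ with $h_m(H^+)>0$. Then either $m$ is carried by one orbit of $H$, or
\[ h_m\ge h_m(H^+)+\tr(\g/\h)^+ . \]
\end{theoremD}

This applies to $\mathbf{SO}(2,1)\subset\mathbf{SL}_3(\R)$. When $m$ is $H^+$-invariant, the second alternative says that $m$ has maximal entropy, and we recover a case of Ratner's theorem \cite{Ra}. Theorem D assumes neither unipotent invariance nor a higher rank action.

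The strategy is as follows. We project $m$ along the local orbits of a subgroup $H$ and magnify the projection. This gives a random tangent measure on $\g/\h$, whose law is equivariant under $H$ and $a$. It is also invariant under dilations, and these play the role of a second diagonalizable element commuting with $a$. We deduce that the tangent measure is a product over the weight spaces of $a$. Positive entropy along $H^+$ makes it a product over the weight spaces of a conjugate of $a$ as well. A measure that is a product in two different ways is invariant under translations, and these translations produce entropy.

Several ideas come from elsewhere. The passage from slices to invariant measures is Furstenberg's \cite{Fu}. Tangent distributions and their Palm property are due to M\"orters and Preiss \cite{MP} and Hochman \cite{Ho}. Obtaining invariance from product structures is the high entropy method of Einsiedler and Katok \cite{EK}. Dimension transverse to $H$ is the central quantity in \cite{LM}. That positive dimension of the fibres should raise the dimension of a projection is an idea of Wu \cite{Wu2}, applied to iterated function systems in \cite{LPTX,LPZ}.

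Section 2 recalls conditional measures. Section 3 is about tangent measures and involves no dynamics. Section 4 contains the two general results, theorems \ref{th.saturation} and \ref{th.orbit}. We specialize them to hyperbolic spaces in section 5 and apply them to limit sets in section 6.

We write $\Ent$ for Shannon entropy, $I$ for mutual information and $D$ for relative entropy. The translate of a measure $\nu$ by a vector $v$ is $\nu+v$.

\section{Conditional measures along a subgroup}
\subsection{Definitions}
Until the end of section 4, $G$ is a linear Lie group, $\Gamma$ a discrete subgroup, $X=G/\Gamma$, and $a=\exp\mathsf x$ with $\ad\mathsf x$ diagonalizable over $\R$. All invariant measures on $X$ are compactly supported $a$-invariant probability measures.

If $E$ is an $a$-invariant subquotient of $\g$, then $E_\lambda$ is the subspace of \emph{weight} $\lambda$, on which $a$ acts by $e^\lambda$. We write $E_{>\theta}=\bigoplus_{\lambda>\theta}E_\lambda$, and similarly $E_{\le\theta}$, $E^+=E_{>0}$ and $E^-=E_{<0}$. We put $\tr E=\sum\lambda\dim E_\lambda$. Invariant subspaces are called \emph{graded}. Norms are chosen so that the weight spaces are orthogonal.

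Let $N^\pm=\exp\g^\pm$ and $N=N^+$. An \emph{unstable subgroup} is a group $U=\exp\uu$, with $\uu$ a graded subalgebra of $\g^+$. Let $B^U$ be the image of the unit ball of $\uu$, and $B^U_n=a^{-n}B^Ua^n$. Stable subgroups are treated by replacing $a$ with $a^{-1}$.

An invariant measure $m$ has conditional measures $m^U_x$ along $U$. They are Radon measures on $U$, defined up to a scalar. We use the following facts, see \cite[sections 6 and 7]{EL} and \cite[sections 2 and 3]{Du}.
\begin{itemize}
\item If $X'$ is conull, then $ux\in X'$ for almost every $x$ and $m^U_x$-almost every $u$. The measure $m^U_{ax}$ is the conjugate of $m^U_x$ by $a$. Conditional measures along a subgroup of $U$ are obtained by disintegrating those along $U$.
\item The limit of $-\frac1n\log m^U_x(B^U_n)$ exists almost everywhere. If $m$ is ergodic it is a constant $h_m(U)\in[0,\tr\uu]$, and $h_m(N^\pm)=h_m$. In general it is the value of this constant for the ergodic component of $x$.
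\end{itemize}

Let $m$ be ergodic. The \emph{hull} $\uu_m$ is the smallest graded subalgebra of $\uu$ whose exponential carries $m^U_x$. By ergodicity it does not depend on $x$. The conditional measures along $U$ and along $\exp\uu_m$ coincide. In particular $h_m(U)=h_m(\exp\uu_m)$, and $\uu_m\ne0$ if $h_m(U)>0$. The hull of a subgroup of $U$ is contained in $\uu_m$. We write $\n^\pm_m$ for the hulls of $N^\pm$.

\subsection{Partitions and plaques}\label{ss.plaques}
Let $H$ be a closed subgroup normalized by $a$, and $\rr$ a graded complement of $\h$ in $\g$. Every element of $G$ close to the identity is uniquely written $b\exp w$, with $b\in H$ and $w\in\rr$ small.

Let $\PP$ be a finite partition of a compact neighbourhood of $\supp m$ into very small sets. We choose it so that the $r$-neighbourhood of the boundaries has measure $O(r)$. Put $\PP^n=\bigvee_{k=0}^{n-1}a^{-k}\PP$. Since the atoms are small compared with the injectivity radius, induction on $k$ gives:
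\begin{equation}\label{eq.bowen}
\begin{gathered}
\text{if } b,w \text{ are small and } b\exp(w)x\in\PP^n(x),\\
\text{then } a^kba^{-k} \text{ and } a^kw \text{ are small for } 0\le k<n.
\end{gathered}
\end{equation}

In each atom $A$ choose a point $x_A$, and set $\tau(b\exp(w)x_A)=w+c_A$. The vectors $c_A\in\rr$ are chosen so that the images of distinct atoms are far apart. The level sets of $\tau$ are the \emph{plaques} of $H$, and they form a measurable partition $\eta_H$. If $y=b\exp(w)x$ and $x$ lie in the same atom, then
\begin{equation}\label{eq.tau}
\tau(y)-\tau(x)=\iota_xw+O(|w|^2),\qquad|\tau(y)-\tau(x)|\asymp|w|,
\end{equation}
where $\iota_x$ is a linear automorphism of $\rr$, with $\iota_x^{\pm1}$ uniformly bounded.

\begin{lemma}\label{l.partition}
If $U$ is an unstable subgroup, $\frac1n\Ent_m(\PP^n|\eta_U)$ converges to the average of the entropy along $U$ over the ergodic components of $m$.
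\end{lemma}
\begin{proof}
By \eqref{eq.bowen}, the set $\PP^n(x)\cap\eta_U(x)$ is contained in $B^U_{n-1}x$. By Borel--Cantelli, the distance from $a^kx$ to the boundaries is at least $c(x)(k+1)^{-2}$. So for any $\varepsilon>0$ this set contains $B^U_{\lceil(1+\varepsilon)n\rceil}x$ when $n$ is large. Hence the information functions, divided by $n$, converge almost everywhere to the required limit. They are uniformly integrable because $\PP^n$ has at most $e^{Cn}$ atoms.
\end{proof}

The next lemma is a form of Furstenberg's correspondence, proved by Misiurewicz's method.

\begin{lemma}\label{l.variational}
Let $\Omega\subset X$ be compact and $a$-invariant. Let $\mathcal N(n)$ be the largest cardinality of a set $S\subset B^U$ such that $u'u^{-1}\notin B_n^U$ for distinct $u,u'\in S$, and $Sx\subset B^N_n\Omega$ for some $x\in X$. Then
\[ \limsup\tfrac1n\log\mathcal N(n)\le\sup\{h_m(U)\ ;\ m\text{ ergodic},\ \supp m\subset\Omega\}. \]
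\end{lemma}
\begin{proof}
Let $\alpha$ be the left side. Choose extremal $S_n,x_n$ along a sequence realizing $\alpha$. Keeping a fixed proportion of $S_n$, we may assume that its diameter is small. Let $\sigma_n$ be the uniform measure on $S_nx_n$, and let $m$ be a limit point of $m_n=\frac1n\sum_{k<n}a^k_*\sigma_n$. Since $a^kS_nx_n\subset B^N_{n-k}\Omega$, the measure $m$ is invariant and carried by $\Omega$.

Choose $\PP$ as above, covering the closure of $B^N\Omega$. By \eqref{eq.bowen}, $\PP^{n+1}$ separates the points of $S_nx_n$, and on this set $\PP^{k+1}$ determines the plaque $\eta_U(a^ky)$. Fix $q$, cut $[0,n]$ into blocks of length $q$ in the $q$ possible ways, and use the chain rule and concavity:
\[ q\log|S_n|\le\sum_{k<n}\Ent_{a^k_*\sigma_n}(\PP^{q+1}|\eta_U)+O(q^2)\le n\Ent_{m_n}(\PP^{q+1}|\eta_U)+O(q^2). \]
The partition $\eta_U$ is an increasing limit of finite partitions with $m$-null boundaries, so the last conditional entropy is upper semicontinuous at $m$. Therefore $\Ent_m(\PP^{q+1}|\eta_U)\ge q\alpha$ for all $q$, and lemma \ref{l.partition} concludes.
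\end{proof}

\section{Tangent measures}
\subsection{Palm distributions}
Let $E$ be a Euclidean space. Let $\mathcal M$ be the set of Radon measures on $E$ whose support contains $0$, taken up to a positive factor. We normalize the integral of a fixed bump function at $0$ and use the vague topology. Then $\mathcal M$ is a Polish space on which $\mathbf{GL}(E)$ acts continuously.

Let $P$ be a probability measure on $\mathcal M$ and $Q$ a positive definite symmetric matrix. Choose $\nu$ with law $P$ and, independently, a centred Gaussian vector $\zeta$ with covariance $Q^{-1}$. Consider the probability measure
\begin{equation}\label{eq.Pi}
\Pi(dv)=\text{const}\cdot e^{-\langle Qv,v\rangle/2}\,(\nu+\zeta)(dv).
\end{equation}

\begin{definition}
We say that $P$ is \emph{$Q$-Palm} if $\Pi$ is almost surely well defined and the conditional law of $\zeta$ given $\Pi$ is $\Pi$. A \emph{Palm distribution} is a dilation-invariant $P$ that is $Q$-Palm for $Q=\mathrm{Id}$.
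\end{definition}

Given $Q'\ge Q$, put $R=Q'-Q$ and $\omega=R\zeta+\xi$, where $\xi$ is an independent centred Gaussian vector with covariance $R$. We call $\omega$ an \emph{observation of precision $R$}.

\begin{lemma}\label{l.psi}
A Palm distribution is $Q$-Palm for every $Q$. In particular its linear images are Palm distributions. There is a function $\psi$ such that, for $Q\le Q'$,
\[ \psi(Q')-\psi(Q)=I(\zeta;\omega|\Pi)\le\tfrac12\log\det(Q'Q^{-1}). \]
\end{lemma}
\begin{proof}
Suppose that $P$ is $Q$-Palm. By Bayes' formula, the law of $\zeta$ given $(\Pi,\omega)$ is proportional to $e^{\langle\omega,v\rangle-\langle Rv,v\rangle/2}\Pi(dv)$. The vector $\zeta'=\zeta-Q'^{-1}\omega$ is Gaussian with covariance $Q'^{-1}$ and independent of $\nu$. Completing the square, its law given $(\Pi,\omega)$ is the measure \eqref{eq.Pi} built from $\nu,\zeta',Q'$. So $P$ is $Q'$-Palm. By dilation invariance we may start from an arbitrarily small $Q$, which proves the first claim.

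The same formula shows that two observations with independent noises carry the same information as their sum, whose precision is the sum of the precisions. By the chain rule, $I(\zeta;\omega|\Pi)$ is thus additive along chains $Q\le Q'\le Q''$. This defines $\psi$. Finally $I(\zeta;\omega|\Pi)\le I(\zeta;\omega)=\frac12\log\det(Q'Q^{-1})$.
\end{proof}

\subsection{Product structure and invariance}
Let $E=V\oplus W$ be an orthogonal splitting. For matrices $A\le A'$ on $V$ and $B\le B'$ on $W$, put
\[ \Delta(A,A';B,B')=\psi(A'\oplus B)+\psi(A\oplus B')-\psi(A\oplus B)-\psi(A'\oplus B'). \]
Take $Q=A\oplus B$ and $Q'=A'\oplus B'$. The two components of $\omega$ are independent given $\zeta$, so
\[ \Delta(A,A';B,B')=I(\omega_V;\omega_W|\Pi),\qquad0\le\Delta\le\tfrac12\log\det(A'A^{-1}). \]
Being a mixed difference, $\Delta$ is additive when either range is subdivided. Being non-negative, it increases when either range is enlarged. For intervals, let $\Delta([s,s']\times[t,t'])$ be its value at the scalar matrices $e^{2s},e^{2s'},e^{2t},e^{2t'}$. By dilation invariance, this is unchanged when both intervals are translated by the same amount. Put $c(P)=\Delta([0,1]^2)$.

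\begin{lemma}\label{l.product}
Let $P$ be a Palm distribution.
\begin{enumerate}
\item If $c(P)=0$, then $\nu$ is almost surely a product over $V\oplus W$.
\item Let $g$ be a positive definite symmetric matrix preserving $V$ and $W$, whose eigenvalues on $V$ are all smaller than those on $W$. Then $c(g^nP)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Given $\Pi$, the vectors $\omega_V$ and $\omega_W$ are independent. Gaussian characteristic functions do not vanish, so $\zeta_V$ and $\zeta_W$ are independent too. Thus $\Pi$ is a product, and so is $\nu$.

2. The quantity $\Delta([0,1]\times[0,\infty[)$ is finite, so $\rho(t)=\Delta([0,1]\times[t,\infty[)$ tends to $0$ as $t\to\infty$. Let the logarithms of the eigenvalues of $g$ lie in $[\kappa_0,\kappa]$ on $V$, and be at least $\kappa+2\varepsilon$ on $W$. Put $k=\lfloor\varepsilon n\rfloor$.

The square $[0,k]^2$ contains $k$ unit squares along its diagonal, and $\psi_{g^nP}(Q)=\psi_P(g^nQg^n)$. Hence
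\[ k\,c(g^nP)\le\Delta_{g^nP}([0,k]^2)\le\Delta_P\big([n\kappa_0,n\kappa+k]\times[n(\kappa+2\varepsilon),\infty[\big). \]
Cover the first interval by unit intervals and translate each of them to $[0,1]$. This bounds the right side by $O(n)\rho(\varepsilon n)=o(k)$.
\end{proof}

For $\nu\in\mathcal M$, let $S(\nu)$ be the linear span of $\supp\nu$. Let $L(\nu)$ be the closed group of vectors $v$ such that $\nu+v$ is proportional to $\nu$. Clearly $L(\nu)\subset S(\nu)$.

\begin{lemma}\label{l.invariance}
\begin{enumerate}
\item If $P$ is dilation-invariant, then almost surely $L(\nu)$ is a linear subspace and $\nu+v=\nu$ for $v\in L(\nu)$.
\item Let $A:V\to W$ be linear, with graph $V'$. If $\nu\in\mathcal M$ is a product both over $V\oplus W$ and over $V'\oplus W$, then $Av\in L(\nu)$ for every $v\in V\cap\supp\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. A random variable in $[0,\infty]$ with dilation-invariant law takes only the values $0$ and $\infty$. Apply this to the distance from $0$ to the other components of $L(\nu)$, which is positive. Then apply it to the norm of the linear form $\ell$ on $L(\nu)$ defined by $\nu+v=e^{\ell(v)}\nu$, which is finite.

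2. Write $\nu=\nu_V\otimes\nu_W=\nu'_{V'}\otimes\nu'_W$ and disintegrate along $W$. We find that $\nu'_W+Av$ is proportional to $\nu_W$ for $\nu_V$-almost every $v$. By continuity this holds for all $v\in\supp\nu_V$. Compare with $v=0$.
\end{proof}

\subsection{The tangent distributions of a measure}
Let $\mu$ be a compactly supported probability measure on $E$, and let $\mu_{p,t}\in\mathcal M$ be its image under $v\mapsto e^t(v-p)$. Choose $p$ with law $\mu$ and, independently, $t$ uniformly in $[0,T]$.

We call a family $(P_p)$ \emph{natural} if, for every $C^1$ diffeomorphism $\phi$ between open subsets of $E$, there is a $\mu$-conull set such that $P_{\phi(p)}=D\phi_p\,P_p$ whenever $p$ and $\phi(p)$ both belong to it.

\begin{proposition}\label{p.tangent}
\begin{enumerate}
\item Along some sequence $T\to\infty$, the law of $(p,\mu_{p,t})$ converges to $\mu(dp)P_p(d\nu)$, where $(P_p)$ is a natural family of Palm distributions.
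\item If $\mu$ has no atoms and almost surely $\nu$ is the Dirac mass at $0$, there is a natural family $(\vartheta_p)$ of probability measures on the projective space of $E$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Let $\zeta$ be an independent standard Gaussian vector. The law of $\zeta$ given $t$ and $p-e^{-t}\zeta$ is exactly the measure $\Pi$ that \eqref{eq.Pi} associates with $\mu_{p,t}$ and $Q=\mathrm{Id}$. So the mean of $\Pi$ is the standard Gaussian measure, and the laws of $(p,\Pi,\zeta)$ are tight.

Pass to a limit. Since $e^{-t}\zeta\to0$ in probability, in the limit $\zeta$ has law $\Pi$ given $(p,\Pi)$. In particular $\zeta\in\supp\Pi$. Under this condition, \eqref{eq.Pi} determines $\nu\in\mathcal M$ as a continuous function of $(\Pi,\zeta)$. Hence $(p,\mu_{p,t})$ converges in law, and $\zeta$ remains independent of the limit $(p,\nu)$. Averaging over $t$ makes $P_p$ dilation-invariant. So $P_p$ is a Palm distribution. The first marginal is always $\mu$, so the convergence extends to bounded test functions that are measurable in $p$ and continuous in $\nu$.

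Now fix $\phi$. By the Lebesgue decomposition, after discarding a null set and the preimage of a null set, we may restrict to a set $A$ on which $\mu$ and $\phi^*\mu$ are equivalent. By Besicovitch's differentiation theorem, for almost every $p\in A$ there is $c>0$ with
\begin{equation}\label{eq.density}
|\phi^*\mu-c\mu|(B(p,r))=o\big(\mu(B(p,r))\big)\qquad(r\to0).
\end{equation}
Thus if $t_j\to\infty$ and $\mu_{p,t_j}\to\nu$, then $\mu_{\phi(p),t_j}\to D\phi_p\nu$. Together with tightness, this shows that on $A$ the law of $(p,\mu_{\phi(p),t})$ converges to $\mu(dp)\,D\phi_pP_p$. By the change of variable $p'=\phi(p)$, which has an integrable density, it also converges to $\mu(dp)P_{\phi(p)}$.

2. Let $\vartheta_{p,t}$ be the law of the line through $p'-p$, where $p'$ is chosen from the normalized restriction of $\mu$ to $B(p,e^{-t})$. This makes sense because $\mu$ has no atoms. Let $\mu(dp)\vartheta_p$ be a limit point of $\mu(dp)\frac1T\int_0^T\vartheta_{p,t}\,dt$ along our sequence.

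By assumption, for each $C>1$ the ratio $\mu(B(p,Ce^{-t}))/\mu(B(p,e^{-t}/C))$ tends to $1$ in probability. By \eqref{eq.density}, for $p\in A$ the normalized restrictions of $\mu$ to $B(p,e^{-t})$ and of $\phi^*\mu$ to $\phi^{-1}B(\phi(p),e^{-t})$ therefore become close in total variation, in probability. So $\vartheta_{\phi(p),t}$ becomes close to $D\phi_p\vartheta_{p,t}$, and we conclude as in 1.
\end{proof}

\section{Transverse dimension}
\subsection{Statements}
Let $m$ be an ergodic invariant measure on $X$, and $H$ a closed subgroup normalized by $a$. Both $H$ and $a$ act linearly on $E=\g/\h$, which we identify with $\rr$. Put $H^\pm=\exp\h^\pm$, and let $\h_m^\pm$ be the hulls of these groups.

Every $v\in N^-$ is uniquely written $b\exp w$ with $b\in H^-$ and $w\in E^-$. Indeed this is true near the identity, and $a$ contracts $N^-$. The \emph{leading term} of $v$ is the non-zero component of $w$ whose weight is closest to $0$; it is $0$ if $w=0$. Let $E_m^-$ be the smallest subspace containing the leading term of $m^{N^-}_x$-almost every $v$. It is graded, and by ergodicity it does not depend on $x$. It vanishes exactly when $m^{N^-}_x$ is carried by $H^-$. We define $E_m^+$ symmetrically.

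\begin{theorem}\label{th.saturation}
Let $F$ be the span of the vectors $\mathsf u_1\cdots\mathsf u_k\,w$, where $k\ge1$, $\mathsf u_i\in\h^+_m$ and $w\in E_m^-$. Then
\[ h_m\ge h_m(H^+)+\tr F^+ . \]
\end{theorem}

\begin{theorem}\label{th.orbit}
Assume that $a\in H$, that the measures $m_x^{N^\pm}$ are carried by $H^\pm$, and that no non-zero vector of $E$ is annihilated by both $\h_m^+$ and $\h_m^-$. Then $m$ is carried by one orbit of $H$.
\end{theorem}

\subsection{Transverse tangent measures}
We may assume that $E\ne0$. Apply proposition \ref{p.tangent} to $\mu=\tau_*m$, and put $P_x=\iota_x^{-1}P_{\tau(x)}$. From now on $T$ tends to infinity along the sequence given by that proposition, or along subsequences. ``Almost surely'' refers to $m(dx)P_x(d\nu)$.

There is a conull set $X'$ such that, for all $k$ in the group generated by $H$ and $a$,
\begin{equation}\label{eq.equivariance}
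P_{kx}=kP_x\qquad\text{whenever }x,kx\in X'.
\end{equation}
Indeed $k$ maps local orbits of $H$ to local orbits of $H$. So near $x$ we have $\tau\circ k=\phi\circ\tau$ for a local diffeomorphism $\phi$, whose differential at $\tau(x)$ is $\iota_{kx}k\iota_x^{-1}$. The same $\phi$ serves for all nearby pairs $(x,k)$. Hence countably many such maps suffice, and \eqref{eq.equivariance} follows from naturality.

\begin{lemma}\label{l.structure}
Almost surely $S(\nu)$ and $L(\nu)$ are graded, and $\h_m^\pm S(\nu)\subset L(\nu)$.
\end{lemma}
\begin{proof}
Fix a weight $\kappa$, and let $V=E_{\le\kappa}$ and $W=E_{>\kappa}$. By \eqref{eq.equivariance} and lemma \ref{l.product}, $c(P_{a^nx})=c(a^nP_x)\to0$. Since $m$ is invariant, $c(P_x)=0$ almost everywhere. So $\nu$ is almost surely a product over $V\oplus W$. As $\kappa$ is arbitrary, $\nu$ is a product over the weight spaces. Hence $L(\nu)$ is graded, and $S(\nu)$ is spanned by the weight vectors in $\supp\nu$.

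For $m_x^{H^+}$-almost every $u$, the same holds for $P_{ux}=uP_x$. Choose a countable set of such $u$, dense in the support of $m^{H^+}_x$. Each $u$ preserves $W$. So $P_x$-almost every $\nu$ is also a product over $u^{-1}V\oplus W$, for all these $u$.

If $v\in E_\kappa\cap\supp\nu$, then $u^{-1}v-v\in W$, and lemma \ref{l.invariance} gives $u^{-1}v-v\in L(\nu)$. Therefore $u^{-1}-1$ maps $S(\nu)$ into $L(\nu)$. So does $\log u$, which acts as a polynomial in $u^{-1}-1$ without constant term. The elements of $\h$ that map $S(\nu)$ into $L(\nu)$ form a graded subalgebra, and this subalgebra must contain $\h_m^+$. The argument for $\h_m^-$ is the same.
\end{proof}

\begin{lemma}\label{l.leading}
Almost surely $E_m^-\subset S(\nu)$.
\end{lemma}
\begin{proof}
Let $E(x)$ be defined like $E_m^-$, using only the elements $v\in B^{N^-}$. Conjugation by $a$ rescales leading terms and contracts $N^-$, so $E(ax)\supset E(x)$. By invariance of $m$ these spaces are equal almost everywhere. Iterating, we see that any neighbourhood of the identity suffices to define $E_m^-$.

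Fix a weight $\kappa<0$ and $\varepsilon>0$. Choose $x$ with law $m$. Then choose $y_1,\dots,y_s$ independently from the conditional measure on the plaque $\eta_{N^-}(x)$. Each $y_l=v_lx$ has law $m$. If $s$ is large, then with probability at least $1-\varepsilon$ those leading terms $w_l$ of the $v_l$ that have weight $\kappa$ span $(E_m^-)_\kappa$.

Let $t$ be independent and uniform in $[0,T]$. Put $n=\lfloor t/|\kappa|\rfloor$, $x'=a^nx$ and $y_l'=a^ny_l$. The pairs $(x',t)$ and $(y'_l,t)$ all have law $m\otimes dt/T$. With probability tending to $1$, the points $x'$ and $y'_l$ lie in the same atom of $\PP$. If $w_l$ has weight $\kappa$, then by \eqref{eq.tau}
\[ e^t\iota_{x'}^{-1}\big(\tau(y_l')-\tau(x')\big)=e^{t-n|\kappa|}w_l+o(1). \]

Pass to a joint limit in law. The measure $\iota_{x'}^{-1}\mu_{\tau(x'),t}$ converges to the tangent measure $\nu$. The measure $\iota_{x'}^{-1}\mu_{\tau(y'_l),t}$ is a translate of it, and converges to $\nu-cw_l$ with $1\le c\le e^{|\kappa|}$. But $\mu_{\tau(y'_l),t}$ converges in law in $\mathcal M$, so this limit also has $0$ in its support. Thus $cw_l\in\supp\nu$. Hence $(E^-_m)_\kappa\subset S(\nu)$ with probability at least $1-\varepsilon$.
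\end{proof}

\subsection{From invariance to entropy}
\begin{proposition}\label{p.entropy}
\begin{enumerate}
\item If a graded subspace $F\subset E^+$ is almost surely contained in $L(\nu)$, then $h_m\ge h_m(H^+)+\tr F$.
\item If $h_m=h_m(H^+)$, then $L(\nu)^+=0$ almost surely.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $c>0$ and put $n=\lfloor T/c\rfloor$. The plaques of $H^+$ refine those of $H$, so by lemma \ref{l.partition}
\begin{equation}\label{eq.upper}
I(\PP^n;\tau)=\Ent_m(\PP^n)-\Ent_m(\PP^n|\eta_H)\le n\big(h_m-h_m(H^+)\big)+o(n).
\end{equation}
We bound the left side from below, one scale at a time.

Let $x$ have law $m$, let $\beta$ be an independent Brownian motion in $E$, and put
\[ \omega_t=e^{2t}\tau(x)+\beta(e^{2t}),\qquad\zeta=-e^{-t}\beta(e^{2t}). \]
Then $e^{-2t}\omega_t=\tau(x)-e^{-t}\zeta$. So the law $\Pi$ of $\zeta$ given $\omega_t$ is the measure \eqref{eq.Pi} built from $\mu_{\tau(x),t}$. Let $\Pi'$ be the law of $\zeta$ given $\omega_t$ and $\PP^n(x)$.

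Fix $K\ge1$, and let $\gamma$ be the centred Gaussian measure with covariance $(e^{2K}-1)^{-1}\mathrm{Id}$. Given $\omega_t$, knowing $\omega_{t+K}$ amounts to knowing the sum of $\zeta$ and an independent vector of law $\gamma$. The function $i(t)=I(\PP^n;\omega_t)$ therefore satisfies
\[ i(t+K)-i(t)=I(\PP^n;\omega_{t+K}|\omega_t)=\mathbf E\,D(\Pi'*\gamma\,\|\,\Pi*\gamma). \]
Also $0\le i(t)\le I(\PP^n;\tau)$. Taking $t$ uniform in $[0,T]$, we get
\begin{equation}\label{eq.average}
\mathbf E\,D(\Pi'*\gamma\,\|\,\Pi*\gamma)\le\frac KT\,I(\PP^n;\tau).
\end{equation}

Put $\theta=t/n$. The mean of $\Pi'$ is the standard Gaussian measure, so we can pass to a joint limit in law of $(x,\theta,\zeta,\Pi,\Pi')$. In the limit $\theta$ is uniform in $[0,c]$, and $\Pi$ is built from $\iota_x\nu$.

We claim that in the limit $\Pi'$ is carried by $\zeta+\iota_xE_{\le\theta}$. Before the limit, let $x'$ be a conditionally independent copy of $x$ given $\omega_t$ and $\PP^n(x)$. Then $\zeta'=\zeta+e^t(\tau(x')-\tau(x))$ is a sample from $\Pi'$. Its unconditional law is standard Gaussian, so $\zeta'-\zeta$ is tight. Write $x'=b\exp(w)x$. By \eqref{eq.tau}, $\zeta'-\zeta-e^t\iota_xw$ tends to $0$ in probability. By \eqref{eq.bowen}, the component of $e^tw$ of weight $\lambda$ is $O(e^{n(\theta-\lambda)})$, which is negligible when $\lambda>\theta$. This proves the claim.

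Let $V=\iota_xL(\nu)_{>\theta}$, and let $\pi$ be the projection onto $V$ along $\iota_x(L(\nu)_{>\theta}^\perp)$. Its norm is uniformly bounded, and it vanishes on $\iota_xE_{\le\theta}$. By the claim, $\pi_*(\Pi'*\gamma)$ is a Gaussian measure on $V$ with covariance $O(e^{-2K})$. Its differential entropy is therefore at most $C-K\dim V$, with $C$ independent of $K$.

On the other hand $\iota_x\nu$ is invariant under $V$, by lemma \ref{l.invariance}. So $\Pi$ is the product of the standard Gaussian measure on $V$ with a measure on $V^\perp$, and $\pi_*(\Pi*\gamma)$ has density at most $1$. Relative entropy decreases under $\pi$, whence
\[ D(\Pi'*\gamma\,\|\,\Pi*\gamma)\ge K\dim L(\nu)_{>\theta}-C . \]

Relative entropy is non-negative and lower semicontinuous. We combine this inequality with \eqref{eq.upper} and \eqref{eq.average}, divide by $K$ and let $K\to\infty$:
\[ h_m-h_m(H^+)\ge c\,\mathbf E\dim L(\nu)_{>\theta}. \]
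For 1, take $c$ larger than all weights; the right side is then at least $\int_0^c\dim F_{>\theta}\,d\theta=\tr F$. For 2, take $c$ smaller than all positive weights; the right side is then $c\,\mathbf E\dim L(\nu)^+$.
\end{proof}

\subsection{Proofs of the theorems}\label{ss.proofs}
\begin{proof}[Proof of theorem \ref{th.saturation}]
By lemmas \ref{l.structure} and \ref{l.leading}, and since $L(\nu)\subset S(\nu)$, we have $F\subset L(\nu)$ almost surely. Apply proposition \ref{p.entropy}.
\end{proof}

\begin{proof}[Proof of theorem \ref{th.orbit}]
We have $h_m(H^\pm)=h_m$. Proposition \ref{p.entropy}, applied to $a$ and to $a^{-1}$, gives $L(\nu)\subset E_0$. By lemma \ref{l.structure}, $L(\nu)$ is stable under $\h_m^\pm$. Comparing weights, it is annihilated by them, so $L(\nu)=0$. The same lemma now gives $S(\nu)=0$. Thus $\nu$ is almost surely the Dirac mass at $0$.

Suppose that $\mu$ has no atoms. Proposition \ref{p.tangent} then yields probability measures $\vartheta_x$ on the projective space of $E$, equivariant as in \eqref{eq.equivariance}. Their average is $a$-invariant. By Poincar\'e recurrence, $\vartheta_x$ is carried by the lines spanned by weight vectors.

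For $m_x^{H^\pm}$-almost every $u$, the same is true of $\vartheta_{ux}=u\vartheta_x$. But if $w$ and $uw$ are both weight vectors, then $uw=w$. The annihilator of a weight vector is a graded subalgebra. Using countable dense sets of $u$, we find that $\vartheta_x$-almost every line is annihilated by $\h_m^+$ and $\h^-_m$. This contradicts the hypothesis.

So $\mu$ has an atom, and some orbit of $H$ has positive measure. This orbit is $a$-invariant, hence conull.
\end{proof}

\begin{proof}[Proof of theorem D]
Here $\h_m^+=\h^+$. If $E_m^-\ne0$, then $F\supset E^+$ by irreducibility, and theorem \ref{th.saturation} gives the inequality.

If $E_m^-=0$, then $h_m(H^-)=h_m>0$, so $\h_m^-=\h^-$. Theorem \ref{th.saturation}, applied to $a^{-1}$, forces $E_m^+=0$. Now theorem \ref{th.orbit} applies.
\end{proof}

\section{Hyperbolic spaces}
\subsection{Basic facts}
Let $\K$ be $\R$ or $\C$. Let $G$ be the projective unitary group of the form $2\,\mathrm{Re}(\bar x_0x_n)+|x_1|^2+\dots+|x_{n-1}|^2$ on $\K^{n+1}$, and let $a=\mathrm{diag}(e,\mathrm{Id},e^{-1})$. The spaces $\g_1$ and $\g_{-1}$ consist of the matrices
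\[ e_u=\begin{pmatrix}0&-u^*&0\\0&0&u\\0&0&0\end{pmatrix},\qquad f_w=e_w^*\qquad(u,w\in\K^{n-1}). \]
If $\K=\C$, the space $\g_2$ is spanned by the matrix $z$ whose only non-zero entry is $i$, in the upper right corner. If $\K=\R$ then $\g_2=0$. Put
\[ q_u(w)=2(w^*u)u-|u|^2w . \]
For $u\ne0$ this is a real linear bijection of $\K^{n-1}$. Matrix multiplication gives
\begin{equation}\label{eq.brackets}
\begin{aligned}
{}[e_u,e_v]&=-2\im(u^*v)\,z,&[z,f_w]&=e_{iw},\\
(\ad e_u)^2f_w&=-e_{q_u(w)},\qquad&(\ad e_u)^3f_w&=6|u|^2\im(w^*u)\,z .
\end{aligned}
\end{equation}
Taking adjoints gives the same relations, up to signs, with $e$ and $f$ exchanged and $z$ replaced by $z^*$.

The fixed points of $a$ in $\partial\Hyp$ are denoted by $0$ and $\infty$, the latter being fixed by $N$. The set $N\cdot0=\partial\Hyp\setminus\{\infty\}$ carries an $N$-invariant metric, Euclidean or Heisenberg, which $a$ multiplies by $e$. It is locally bilipschitz equivalent to the Gromov metrics. An unstable subgroup $U$ has dimension $\tr\uu$, and $m_x^U$ has exact dimension $h_m(U)$ \cite[section 3.1]{Du}.

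The totally geodesic subspaces $Y$ containing the axis are of two kinds. The real ones have $\n_Y=e_\Phi$, where $\Phi\subset\K^{n-1}$ is a real subspace on which $\im(u^*v)$ vanishes. The complex ones have $\n_Y=e_\Phi\oplus\g_2$, where $\Phi$ is a complex subspace. In both cases $\partial Y=N_Y\cdot0\cup\{\infty\}$, and the stable subalgebra of $\g_Y$ is $\n_Y^*$.

If $\n_Y\ne0$, then $\n_Y$ and $\n_Y^*$ generate a semisimple algebra. Its centralizer fixes $Y$ pointwise, so lies in $\g_Y$. By complete reducibility, it annihilates no non-zero vector of $\g/\g_Y$.

\subsection{Invariant measures}\label{ss.measures}
\begin{proof}[Proof of theorem C]
We first identify the hulls $\n_m^\pm$, which are non-zero because $h_m>0$. Write $\n_m^+\cap\g_1=e_{\Phi^+}$ and $\n_m^-\cap\g_{-1}=f_{\Phi^-}$. If $H$ is any unstable subgroup, then $E_m^-\supset f_{\Phi^-}$. Indeed the component of weight $-1$ of $\log v$ is the leading term of $v\in N^-$ whenever it is not zero.

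Apply theorem \ref{th.saturation} to $H=\exp\n_m^+$. As $h_m(H)=h_m$, we get $F^+=0$. By \eqref{eq.brackets}, for $u\in\Phi^+$ and $w\in\Phi^-$:
\begin{enumerate}
\item[(a)] $q_u(w)\in\Phi^+$;
\item[(b)] if $\n_m^+\not\subset\g_1$, then $iw\in\Phi^+$;
\item[(c)] if $\n_m^+\subset\g_1$, then $w^*u$ is real.
\end{enumerate}
The same holds with the signs exchanged.

Suppose that $\n_m^+\subset\g_1$. Then $\Phi^+\ne0$, and $\im(u^*v)$ vanishes on $\Phi^+$ because $\n_m^+$ is a subalgebra. From (a) and (c) we get $\Phi^-\subset\Phi^+$. If $\n_m^-\not\subset\g_{-1}$, then (b) gives $i\Phi^+\subset\Phi^-\subset\Phi^+$, which is impossible. So $\n^-_m\subset\g_{-1}$, and by symmetry $\Phi^+=\Phi^-$.

In the remaining case, (b) applies with both signs, so $\Phi^-=i\Phi^+$. Since $q_u(iu)=-3i|u|^2u$, (a) shows that $\Phi^+$ is complex. Again $\Phi^+=\Phi^-$.

In both cases $\n_m^+=\n_Y$ and $\n_m^-=\n_Y^*$ for some $Y$. By theorem \ref{th.orbit}, $m$ is carried by one orbit of $G_Y$. We write $\Phi$ for $\Phi^\pm$.

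Now let $h_m(U)>0$, so that $0\ne\uu_m\subset\n_Y$. Apply theorem \ref{th.saturation} to $H=U$. We claim that $F$ contains the image of $\n_Y$ in $\g/\uu$. Suppose first that $\uu_m$ contains some $e_u\ne0$. Then $(\ad e_u)^2f_\Phi=e_\Phi$, and if $\Phi$ is complex, $(\ad e_u)^3f_{iu}$ spans $\g_2$. Otherwise $\uu_m=\g_2$, the space $\Phi$ is complex, and $[z,f_\Phi]=e_\Phi$. This proves the claim, and so
\[ h_m\ge h_m(U)+\tr\big(\n_Y/(\uu\cap\n_Y)\big). \]

If $U$ is normal and non-trivial, then $N_Y/(U\cap N_Y)$ is a Euclidean space. The Ledrappier--Young formula \cite[theorem D]{Du} expresses $h_m(N_Y)-h_m(U\cap N_Y)$ as the dimension of a measure on this space. This gives the opposite inequality. If $U$ is trivial, equality is clear because $h_m\le\tr\n_Y$.
\end{proof}

\subsection{Pairs of groups}
Let $\K=\R$ and $d=n-1$, and let $\Gamma_1,\Gamma_2$ be discrete in $G$. We let $a$ act diagonally on $G/\Gamma_1\times G/\Gamma_2$, and take for $U$ the diagonal of $N\times N$.

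\begin{proposition}\label{p.pairs}
Let $m$ be an ergodic invariant measure with $h_m(U)>0$. There are subspaces $Y_1,Y_2$ containing the axis such that one of the following holds.
\begin{enumerate}
\item The measure $m$ is carried by one orbit of $G_{Y_1}\times G_{Y_2}$, and $h_m\ge h_m(U)+\max_i\dim\partial Y_i$.
\item There is an isometry $k:Y_1\to Y_2$, commuting with $a$, such that $m$ is carried by one orbit of $H_k=\{(g_1,g_2)\in G_{Y_1}\times G_{Y_2}\ ;\ kg_1=g_2k\text{ on }Y_1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Identify the hulls $\n_m^\pm$ with subspaces $\Phi^\pm$ of $\R^d\oplus\R^d$, and let $q$ act componentwise. As before, $q_u(\Phi^\mp)\subset\Phi^\pm$ for $u\in\Phi^\pm$. The hull of $U$ contains some $u_0=(v,v)\ne0$, and theorem \ref{th.saturation} gives
\begin{equation}\label{eq.pairs}
h_m\ge h_m(U)+\dim\big((q_{u_0}\Phi^-+\uu)/\uu\big).
\end{equation}

If $\Phi^-$ were contained in one factor, the last term would equal $\dim\Phi^-$. This is impossible, since $\dim\Phi^-\ge h_m$. So $q_w$ is invertible for some $w\in\Phi^-$, whence $\dim\Phi^+\le\dim\Phi^-$ and $q_{u_0}\Phi^-=\Phi^+$. The projections of $\Phi^+$ and $\Phi^-$ to the $i$-th factor are non-zero and satisfy (a) with both signs. So they are one and the same subspace $\Phi_i$, which defines $Y_i$.

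Suppose that $\Phi^+$ contains a non-zero vector of one factor, say $u=(u_1,0)$. Then it contains $q_u\Phi^-=\Phi_1\oplus0$. Hence $\Phi^\pm=\Phi_1\oplus\Phi_2$, and the last term of \eqref{eq.pairs} is $\dim(\Phi_1+\Phi_2)$. Put $H=G_{Y_1}\times G_{Y_2}$.

Otherwise $\Phi^+$ is the graph of a linear bijection $k:\Phi_1\to\Phi_2$ with $kv=v$. Since $q_{u_0}(u_0)=|v|^2u_0$, we have $u_0\in\Phi^-$. So $kq_u(v)=q_{ku}(v)$ for $u\in\Phi_1$, that is,
\[ 2\langle u,v\rangle ku-|u|^2v=2\langle ku,v\rangle ku-|ku|^2v . \]
If $u\notin\R v$, the vectors $ku$ and $v$ are independent, and $|ku|=|u|$. Thus $k$ is an isometry fixing $v$. It commutes with $q_v$, so $\Phi^-=\Phi^+$. It also induces an isometry $Y_1\to Y_2$ commuting with $a$. Put $H=H_k$.

In both cases $\h^\pm=\n_m^\pm$. These generate a semisimple algebra whose centralizer fixes $Y_1\times Y_2$ pointwise, and so lies in $\h$. Theorem \ref{th.orbit} applies.
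\end{proof}

\section{Dimension of slices and intersections}
We now assume that $\Gamma$ is convex cocompact. Passing to a subgroup of finite index changes neither limit sets nor growth exponents, so we take $\Gamma$ torsion-free and contained in $G$. The set
\[ \Omega_\Gamma=\{g\Gamma\ ;\ 0,\infty\in g\Lambda_\Gamma\} \]
is compact and $a$-invariant. By recurrence it carries every $a$-invariant probability measure.

We use the variational principle of Otal and Peign\'e \cite{OP}. For a non-elementary torsion-free discrete group of isometries of $Y$, the supremum of the entropies of the invariant probability measures of the geodesic flow is the growth exponent. For an elementary group these entropies vanish. Lifting to a frame bundle does not change entropy.

\subsection{Slices}\label{ss.slices}
Let $U$ be an unstable subgroup, and let $\alpha(U)$ be the supremum of $h_m(U)$ over the ergodic measures on $\Omega_\Gamma$. If $\infty\in g\Lambda_\Gamma$ and $v\in N$, then $vg\Gamma\in\Omega_\Gamma$ if and only if $v^{-1}\cdot0\in g\Lambda_\Gamma$. So lemma \ref{l.variational}, with $r\asymp e^{-n}$, reads as follows.

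\begin{lemma}\label{l.cover}
For each $\varepsilon>0$ there is $C$ with the following property. If $\infty\in g\Lambda_\Gamma$ and $0<r\le1$, the points of $g\Lambda_\Gamma$ that lie in the unit ball and within distance $r$ of $U\cdot0$ can be covered by $Cr^{-\alpha(U)-\varepsilon}$ balls of radius $r$. \qed
\end{lemma}

\begin{proof}[Proof of theorem A]
Let $Y_0$ contain the axis, and let $U=N_{Y_0}$. Consider a slice of $\Lambda_\Gamma$ by a translate of $\partial Y_0$, containing at least two points. Sending each of two of its points to $\infty$ in turn, we deduce from lemma \ref{l.cover} that its upper box dimension is at most $\alpha(U)$.

Let $m$ be ergodic with $h_m(U)>0$. By theorem C it is carried by an orbit $G_Yg\Gamma$. This orbit is a frame bundle over the quotient of $Y'=g^{-1}Y$ by $\Gamma_{Y'}$, so $h_m\le\delta(\Gamma_{Y'})$. Therefore
\begin{equation}\label{eq.alpha}
h_m(U)\le\delta(\Gamma_{Y'})-\dim\partial Y'+\dim(U\cap N_Y).
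\end{equation}
Under the hypothesis of part 1 we must have $Y'=\Hyp$, which proves part 1. In the real case $\dim(U\cap N_Y)\le\min\{k,\dim\partial Y'\}$. In the case of chains, $U$ is the centre of $N$, and $h_m(U)>0$ forces $Y$ to be complex. So \eqref{eq.alpha} gives the upper bounds in parts 2 and 3.

For the lower bounds, take any $Y$ with $\Gamma_Y$ non-elementary, and with $Y$ complex in part 3. After conjugating $\Gamma$, we may assume that $Y$ contains the axis and that $U\cap N_Y$ is as large as possible. By \cite{OP}, the orbit $G_Y\Gamma$ carries ergodic measures $m$ with $h_m$ arbitrarily close to $\delta(\Gamma_Y)$. As $U$ is normal, \cite[theorem D]{Du} gives
\[ h_m(U)\ge h_m-\dim N_Y+\dim(U\cap N_Y). \]
The measures $m_x^U$ have exact dimension $h_m(U)$ and are carried by slices. So these slices have Hausdorff dimension at least $h_m(U)$.

Finally let $\Sigma$ be a compact $C^1$ submanifold of dimension $k$, in the real case. Cover $\Lambda_\Gamma\cap\Sigma$ by finitely many pieces, each bounded in a chart where $\infty\in\Lambda_\Gamma$. Fix $r>0$. If $\rho$ is small enough, $\Sigma\cap B(\xi,\rho)$ lies within $r\rho$ of a $k$-plane through $\xi$, for every $\xi$ in the piece. After a similarity, lemma \ref{l.cover} covers $\Lambda_\Gamma\cap\Sigma\cap B(\xi,\rho)$ by $C'r^{-\alpha(U)-\varepsilon}$ balls of radius $r\rho$ centred on it. Iterating,
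\[ \dimB(\Lambda_\Gamma\cap\Sigma)\le\alpha(U)+\varepsilon+\log C'/\log(1/r). \]
Let $r$, then $\varepsilon$, tend to $0$.
\end{proof}

In the setting of \cite{Du}, the uniformity of lemma \ref{l.cover} gives an estimate valid at every point and every scale.

\begin{corollary}
Let $\Gamma\subset\mathbf{PU}(1,n)$ be convex cocompact, with Patterson--Sullivan measure $\mu$. Let $\alpha$ be the supremum in part 3 of theorem A. For every $\varepsilon>0$, each \emph{spherical} ball of radius $r$ has $\mu$-measure $O(r^{\delta(\Gamma)-\alpha/2-\varepsilon})$. If no non-elementary subgroup preserves a proper complex subspace, then
\[ \delta(\Gamma)-\alpha/2=\min\{\delta(\Gamma),\,n-1+\delta(\Gamma)/2\}. \]
\end{corollary}
\begin{proof}
Using an element of a fixed compact subset of $G$, send the centre of the ball to $0$ and a point of $\Lambda_\Gamma$ to $\infty$. The ball then lies within Gromov distance $O(r)$ of the vertical chain and $O(\sqrt r)$ of $0$. Dilate by about $r^{-1/2}$ and apply lemma \ref{l.cover}. The limit points in the ball are covered by $O(r^{-\alpha/2-\varepsilon})$ Gromov balls of radius $r$. By the shadow lemma, each has measure $O(r^{\delta(\Gamma)})$.
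\end{proof}

\subsection{Intersections}
Let $\Gamma_1,\Gamma_2$ be convex cocompact groups of M\"obius transformations of $\mathbf S^d$. Call a subgroup of $\Gamma_1$ \emph{shared} if it preserves a totally geodesic subspace, on which its action is isometrically conjugate to that of a subgroup of $\Gamma_2$ on a totally geodesic subspace.

\begin{theorem}\label{th.intersection}
Let $\phi$ be a M\"obius transformation or, if $d=1$, any $C^1$ diffeomorphism. Then $\dimB(\Lambda_{\Gamma_1}\cap\phi(\Lambda_{\Gamma_2}))$ is at most the supremum of $0$, the growth exponents of the shared subgroups, and the numbers
\[ \delta((\Gamma_1)_{Y_1})+\delta((\Gamma_2)_{Y_2})-\max\{\dim\partial Y_1,\dim\partial Y_2\}, \]
where $Y_1,Y_2$ range over the totally geodesic subspaces.
\end{theorem}
\begin{proof}
Let $\alpha$ be this supremum, and let $m$ be an ergodic measure on $\Omega_{\Gamma_1}\times\Omega_{\Gamma_2}$ with positive entropy along the diagonal $U$. In the first case of proposition \ref{p.pairs}, $h_m$ is at most the sum of the entropies of the marginals. Each of these is bounded by the growth exponent of a stabilizer. In the second case, $H_k$ acts on $Y_1$ with compact kernel. The stabilizer in $H_k$ of a point of the orbit gives a shared subgroup, whose growth exponent bounds $h_m$. In both cases $h_m(U)\le\alpha$.

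Lemma \ref{l.variational} now gives the following. If $\infty\in g_i\Lambda_{\Gamma_i}$ for $i=1,2$, the points of $g_1\Lambda_{\Gamma_1}$ that lie in the unit ball and within distance $r$ of $g_2\Lambda_{\Gamma_2}$ can be covered by $Cr^{-\alpha-\varepsilon}$ balls of radius $r$.

Use charts in which $\infty\in\Lambda_{\Gamma_1}$ at the target of $\phi$ and $\infty\in\Lambda_{\Gamma_2}$ at its source. On a ball of small radius $\rho$, the map $\phi$ differs from a similarity by $o(\rho)$, uniformly on compact sets. We conclude by iteration, as for submanifolds.
\end{proof}

Theorem B follows. Indeed, under its hypotheses all shared subgroups are elementary. Also, if some $Y_i$ is proper then its stabilizer has exponent $0$, and the displayed number is not positive.

\subsection{Discussion}
Compactness enters in the choice of $\PP$ and, more seriously, in lemma \ref{l.variational}, where mass could otherwise escape into a cusp. We have not treated geometrically finite groups.

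Theorem A computes the largest dimension of a slice. When this exceeds the expected value, it does not tell us which slices are exceptional.

\begin{question}
Let $\Gamma\subset\mathbf{PSL}_2(\C)$ be convex cocompact, and let $\varepsilon>0$. Are there only finitely many $\Gamma$-orbits of circles whose stabilizer has growth exponent at least $(\delta(\Gamma)-1)_++\varepsilon$?
\end{question}

Theorems \ref{th.saturation} and \ref{th.orbit} hold for every closed subgroup normalized by $a$. However, the first only reaches the module generated by the leading terms. For real and complex hyperbolic spaces, and in theorem D, this module accounts for the whole unstable hull. In general, and already for quaternionic hyperbolic spaces, some directions may arise only as brackets.

\begin{question}
If $\g/\h$ is reducible in theorem D, is $m$ carried by one orbit of a subgroup $L\supset H$ such that $h_m=h_m(H^+)+\tr(\mathfrak l/\h)^+$?
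\end{question}

\end{document}
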